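# Which nonlocal operators are Dirichlet-to-Neumann maps?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Dirichlet-to-Neumann maps of the equations $\operatorname{div}(A\nabla u)=0$ on a ball or half-space, where the symmetric matrix $A$ may depend on all variables. In dimension $n\ge3$, for locally elliptic $A$ integrable up to the boundary, they are exactly the jump operators whose kernel is completely positive, bounded below and of infinite activity. Each of them comes from a smooth positive scalar conductivity. In particular, every lower semicontinuous symmetric kernel comparable to that of a fractional Laplacian on $\mathbb R^d$, $d\ge2$, has an exact Caffarelli–Silvestre extension. In the plane, the Ingerman–Morrow determinant inequalities characterize the Dirichlet-to-Neumann maps of a two-dimensional version of Krein strings. As a consequence we settle the problem of Hauer and Lee on general Bernstein functions for the Laplacian in every dimension.

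## 1. Introduction

### 1.1. Previous results

Caffarelli and Silvestre [CS] realized $(-\Delta)^s$ on $\mathbb R^d$ as the Dirichlet-to-Neumann (DtN) map of $\operatorname{div}(z^{1-2s}\nabla u)=0$ in the half-space. They asked which other operators arise in this way. The known answers rely on separation of variables and Krein's theory of strings.

- Kwaśnicki and Mucha [KM] obtained the complete Bernstein functions of $-\Delta$.
- Assing and Herman [AH] replaced $-\Delta$ by diffusion operators. Hauer and Lee [HL] replaced it by any $m$-accretive operator, and asked whether general Bernstein functions can be reached.
- Kwaśnicki [Kw] treated non-symmetric translation-invariant equations in the half-plane.

For coefficients depending on all variables, [Kw] records the characterization as an open problem. It is also the range question in Calderón's inverse problem. In the plane, Ingerman and Morrow [IM] proved that certain determinant inequalities are necessary, and proposed them as a characterization. The analogue for finite networks is a theorem [CGV, CIM]. Recent work [DMMN, CMMS] gives necessary conditions for radial conductivities.

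The direct problem, expressing a given DtN form as a jump form, is classical [Do, CFY]; see [KaM] for recent results. Camar-Eddine and Seppecher [CES] used thin conducting fibres to obtain nonlocal energies as *limits* of local ones in dimension three. We borrow the idea of fibres, but need an *exact* realization by one smooth coefficient.

### 1.2. Setting

Let $\Omega$ be the unit ball of $\mathbb R^n$, $n=d+1$, and let $\Gamma=\partial\Omega$. Let $Z\subset\Gamma$ be either empty or a single point, and let $Z_s$ be its open $s$-neighbourhood. Put
$$\mathcal D=\{U\in C^\infty(\overline\Omega): U\text{ is constant near }Z\}.$$

A **conductivity** is a measurable, symmetric, positive definite matrix field $A$ such that $A$ and $A^{-1}$ are locally bounded in $\Omega$ and $A\in L^1(\Omega\setminus Z_s)$ for all $s>0$. Its **DtN form** is
$$Q_A(f)=\inf\Big\{\int_\Omega A\nabla U\cdot\nabla U:\ U\in\mathcal D,\ U|_\Gamma=f\Big\},\qquad f\in\mathcal D|_\Gamma .$$
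The same formula defines the DtN form of a scalar or matrix-valued measure.

The case $Z=\emptyset$ is Calderón's setting. If $Z$ is a point, a Möbius map sends it to infinity and keeps scalar coefficients scalar. We then have the half-space, with coefficients locally integrable up to the boundary and data in $C_c^\infty(\mathbb R^d)+\mathbb R$. This includes the weights $z^{1-2s}$.

For a symmetric measure $J$ on $\Gamma\times\Gamma$, write
$$\mathcal E_J(f)=\tfrac12\iint (f(x)-f(y))^2\,J(dx,dy).$$

### 1.3. Results

**Theorem 1.** *Let $n\ge3$. For a quadratic form $Q:\mathcal D|_\Gamma\to[0,\infty)$, the following are equivalent.*

*(a) $Q=Q_A$ for some conductivity $A$.*

*(b) $Q=Q_w$ for some scalar conductivity $w\in C^\infty(\Omega)$.*

*(c) $Q=\mathcal E_J$ with $J=K\,\mu\otimes\mu$, where $\mu$ is a probability measure on $\Gamma$ and $K:\Gamma\times\Gamma\to[0,\infty]$ satisfies:*

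1. *(complete positivity) $K(x,y)=\int_T g(t,x)g(t,y)\,\lambda(dt)$ for a measurable $g\ge0$ and a $\sigma$-finite measure $\lambda$;*
2. *(lower bound) $K\ge c$ a.e., for some $c>0$;*
3. *(infinite activity) $\iint_{X\times X}K\,d\mu\,d\mu=\infty$ whenever $\mu(X)>0$.*

*In (b), $w$ can be chosen to agree with any given smooth positive function $w_0$ on any given compact subset of $\Omega$.*

Now let $k>0$ be a symmetric measurable kernel on $\mathbb R^d$ with $\int_B\int_{\mathbb R^d}(1\wedge|x-y|^2)\,k<\infty$ for all balls $B$. Define the symmetric operator $\mathcal L_k$, from test functions to distributions, by
$$\langle\mathcal L_kf,f\rangle=\tfrac12\iint(f(x)-f(y))^2k(x,y)\,dx\,dy .$$

**Corollary 2.** *Let $d\ge2$.*

*(i) $\mathcal L_k$ is the DtN map of a conductivity on $\mathbb R^{d+1}_+$ if and only if $k$ is completely positive, $k(x,y)\ge\varphi(x)\varphi(y)$ for some measurable $\varphi>0$, and $\iint_{X\times X}k=\infty$ whenever $|X|>0$.*

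*(ii) This is the case if $k$ is lower semicontinuous off the diagonal and $k(x,y)\ge\kappa(|x-y|)$, where $\kappa\ge0$ is nonincreasing and $\int_{|h|<1}\kappa(|h|)\,dh=\infty$.*

*(iii) In these cases there is a smooth $w>0$ on $\mathbb R^{d+1}_+$ such that every $f\in C_c^\infty(\mathbb R^d)$ has a bounded, smooth variational extension $u$ with*
$$\operatorname{div}(w\nabla u)=0,\qquad \int w|\nabla u|^2=\langle\mathcal L_kf,f\rangle,\qquad -\lim_{z\downarrow0}w\,\partial_zu(\cdot,z)=\mathcal L_kf,$$
*the limit being taken in distributions.*

If measures are admitted as coefficients, as in Krein's theory, no restriction remains.

**Theorem 3.** *Let $n\ge3$. Every form $\mathcal E_J$ that is finite on $\mathcal D|_\Gamma$ equals $Q_m$ for a positive scalar measure $m$ on $\Omega$, finite outside each $Z_s$.*

The plane is different. Let $n=2$ and $Z=\emptyset$. A **planar string** is a finite measure $\sigma$ on $\overline\Omega$, with values in symmetric positive semidefinite matrices, such that
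$$\int\nabla\Phi:d\sigma=0\quad\text{for all }\Phi\in C^1(\overline\Omega;\mathbb R^2)\text{ vanishing on }\Gamma .$$
Inside $\Omega$, such a $\sigma$ is the cofactor matrix of the Hessian of a convex function. The function $x^2/2+\phi(z)$ gives Krein's equation $u_{zz}+\phi''u_{xx}=0$.

Call $J$ **circularly totally nonnegative** if $\det[J(I_i\times I'_l)]_{i,l\le N}\ge0$ whenever $I_1,\dots,I_N,I'_N,\dots,I'_1$ are disjoint closed arcs in this cyclic order.

**Theorem 4.** *Let $n=2$. For a quadratic form $Q:C^\infty(\Gamma)\to[0,\infty)$, the following are equivalent.*

*(a) $Q=Q_\sigma$ for a planar string $\sigma$.*

*(b) $Q$ is a pointwise limit of forms $Q_{A_i}$, with each $A_i$ smooth and positive definite on $\overline\Omega$.*

*(c) $Q(f)=\int_\Gamma|f'|^2d\kappa+\mathcal E_J(f)$, with $\kappa$ a finite positive measure and $J$ circularly totally nonnegative.*

Thus the Ingerman–Morrow condition is sufficient once the class of coefficients is closed up, as it is in Krein's theorem.

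**Corollary 5.** *Let $\psi(\lambda)=c_0+c_1\lambda+\psi_0(\lambda)$ be a Bernstein function, where $\psi_0(\lambda)=\int(1-e^{-\lambda t})\,\nu(dt)$ and $\nu\neq0$.*

*(i) Let $d\ge2$, and let $P$ be $-\Delta$ or any symmetric uniformly elliptic operator $-\operatorname{div}(a\nabla)$ on $\mathbb R^d$. Then $\psi_0(P)$ is the DtN map of a scalar measure on $\mathbb R^{d+1}_+$. It is the DtN map of a conductivity, and then of a smooth scalar one, if and only if $\nu$ is infinite.*

*(ii) Let $d=1$. If $\psi_0(-\Delta)$ is the DtN map of a conductivity, or a pointwise limit of such forms, then $\psi$ is a complete Bernstein function.*

The terms $c_0$ and $c_1P$ are the Robin and Wentzell terms of [HL]. So for the Laplacian, with $x$-dependent coefficients allowed, the answer to the question of [HL] is yes when $d\ge2$ and no when $d=1$.

**Scope.** We do not characterize the smaller class of coefficients that are uniformly elliptic up to $\Gamma$. Our weights are not claimed to lie in $A_2$, and boundary values are taken in the variational sense. We do not treat non-symmetric equations or abstract Banach spaces.

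### 1.4. Two conventions

Let $\varrho_s(x,y)=0$ if both $x,y\in Z_s$, and $\varrho_s(x,y)=|x-y|^2$ otherwise. If $\mathcal E_J$ is finite on $\mathcal D|_\Gamma$, then
$$\iint\varrho_s\,dJ<\infty .\tag{1}$$
Indeed, take $\chi\in\mathcal D$ equal to $0$ near $Z$ and to $1$ off $Z_s$. If $x,y\in\Gamma$ and $\chi(x)=1$, then $|x-y|\le|\chi(x)x-\chi(y)y|+|\chi(x)-\chi(y)|$.

Fix a countable family $(F_k)$ in $\mathcal D$ such that each $F\in\mathcal D$ is a $C^1$ limit of members that are all constant on one set $Z_s$. On functions constant on $Z_s$, the square roots of all our forms are seminorms bounded by $C_s\|\nabla F\|_\infty$. It therefore suffices to check inequalities between these forms on the $F_k$.

## 2. Theorem 1: (a) implies (c)

We use Feller's kernel, as in [CFY], but give a direct proof.

Put $E_t(u,v)=\int_\Omega(A\nabla u\cdot\nabla v+tuv)$. Let $\mathcal H_0$ be the $E_1$-closure of $C_c^\infty(\Omega)$, and let $\mathcal A\ge0$ be the operator on $L^2(\Omega)$ associated with $(E_0,\mathcal H_0)$.

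The space $\mathcal H_0$ is stable under Lipschitz maps fixing $0$, and its bounded elements are stable under multiplication by $\mathcal D$. It contains every $U\in\mathcal D$ that vanishes on $\Gamma$, because cutting $U$ off near $\Gamma$ keeps its gradient bounded and $A$ is integrable on its support.

For $t>0$ and $f=F|_\Gamma$, let $H_tf$ minimize $E_t$ on $F+\mathcal H_0$. It is continuous in $\Omega$ by De Giorgi–Nash. By truncation, $0\le f\le1$ implies $0\le H_tf\le1$. Hence $H_tf(p)=\int f\,d\omega_{t,p}$ for sub-probability measures $\omega_{t,p}$ on $\Gamma$. The Euler equations give
$$H_sf-H_tf=(t-s)(\mathcal A+s)^{-1}H_tf ,\tag{2}$$
and this extends to bounded Borel $f$.

By (2) and Harnack's inequality, all the $\omega_{t,p}$ have the same null sets, and they decrease in $t$. Suppose they are nonzero. Let $\mu$ be $\omega_{1,0}$ normalized, let $g(t,p,\cdot)$ be a jointly measurable density of $\omega_{t,p}$ with respect to $\mu$, and set
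$$K^t(x,y)=\int_0^t\!\!\int_\Omega g(s,p,x)g(s,p,y)\,dp\,ds,\qquad K=K^\infty .$$
Condition 1 holds by definition. Condition 2 holds because $\omega_{s,p}\ge\omega_{1,p}\ge c'\mu$ for $s\le1$ and $|p|\le\frac12$.

**The form.** Let $q_t(f,f')=E_t(H_tf,H_tf')$. Then $q_t(f,f')-q_s(f,f')=(t-s)\int H_tf\,H_sf'$, and $q_s\to Q_A$ as $s\downarrow0$. Therefore
$$q_t(f,f')=Q_A(f,f')+\iint f(x)f'(y)K^t\,d\mu\,d\mu .$$
Since $Q_A(\cdot,1)=0$, it follows that
$$Q_A(f)-\mathcal E_{K^t\mu\otimes\mu}(f)=q_t(f,f)-q_t(1,f^2).\tag{3}$$

Put $e=H_t1$, and let $F\in\mathcal D$ be any extension of $f$. Completing the square gives
$$E_t(F,F)\ge E_t\Big(e,\frac{F^2}{e+\varepsilon}\Big)=\frac{q_t(1,f^2)}{1+\varepsilon}.$$
So (3) is nonnegative. On the other hand,
$$q_t(f,f)\le E_t(eF,eF)=E_t(e,eF^2)+\int e^2A\nabla F\cdot\nabla F,$$
and $E_t(e,eF^2)=q_t(1,f^2)$. As $t\to\infty$ we have $e\to0$ in $L^2$, since $t\|e\|_2^2\le E_t(1-\phi,1-\phi)$ for every $\phi\in C_c^\infty(\Omega)$. By dominated convergence, (3) tends to $0$. Thus $Q_A=\mathcal E_{K\mu\otimes\mu}$.

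If all $\omega_{t,p}$ vanish, the same argument gives $Q_A=0$. Then (c) holds with $\mu$ a point mass and $K=\infty$.

**Condition 3.** Let $h=H_1\mathbf 1_X$. By (2), $H_t\mathbf 1_X=(\mathcal A+1)(\mathcal A+t)^{-1}h$. The spectral theorem gives
$$\iint_{X\times X}K\,d\mu\,d\mu\ \ge\int_1^\infty\|H_t\mathbf 1_X\|_2^2\,dt=\|(\mathcal A+1)^{1/2}h\|_2^2 .$$
If this is finite, then $h\in\mathcal H_0$. But $h$ solves $\operatorname{div}(A\nabla h)=h$, since bounded pointwise limits of solutions are solutions. Hence $h=0$ and $\mu(X)=0$. ∎

## 3. Three lemmas

In Sections 3 and 4, integrals over $\Gamma$ are taken with respect to $\mu$, and inequalities hold almost everywhere. For a function $g\ge0$ on $\Gamma$ we write $|g|=\int g$, and we write $\mathcal E_L$ for $\mathcal E_{L\mu\otimes\mu}$. A **step kernel** is a finite, nonnegative, symmetric function that is constant on products of cells of a finite Borel partition.

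**Lemma 6.** *Conditions 1–3 imply:*

*(S) $K$ is the limit of an increasing sequence of step kernels $K^{(j)}$.*

*(N) If $\mu(X)>0$, then $\sum_i(\int_Xg_i)^2$ is unbounded over finite families of simple functions $g_i\ge0$ with $\sum_i g_i\otimes g_i\le K$.*

*Proof.* Replace $g$ by $(g\wedge l)\mathbf 1_{T_l}$, where $T_l\uparrow T$ and $\lambda(T_l)<\infty$. This gives bounded kernels $G_l\uparrow K$.

Approximate the truncated function in $L^2(\lambda\otimes\mu)$ by nonnegative functions constant on the rectangles of finite partitions. Set the approximant to zero at those $x$ where its $L^2(\lambda)$ error is not small. For each $\varepsilon>0$ we obtain a set $Y$ with $\mu(Y)>1-\varepsilon$, and a finite sum $\tilde G=\sum g_i\otimes g_i$ with simple $g_i\ge0$, such that $\tilde G=0$ off $Y\times Y$ and $|\tilde G-G_l|\le\varepsilon$ on $Y\times Y$.

The step kernels $(\tilde G-\varepsilon)_+$, for $l\in\mathbb N$ and $\varepsilon=2^{-1},2^{-2},\dots$, have supremum $K$. Their running maxima give (S).

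For $\varepsilon\le c$ we have $\tilde G/2\le K$. Also $\iint_{X\times X}\tilde G\to\iint_{X\times X}G_l$ as $\varepsilon\to0$. Condition 3 now gives (N). ∎

**Lemma 7.** *Assume (N). Given a finite Borel partition $\mathcal P$ and $\theta,\delta\in(0,1)$, there are finitely many simple functions $\beta_b\ge0$ with $|\beta_b|>0$, each supported in a cell $I_b\in\mathcal P$, and numbers $0<s_b\le\delta$, such that*
$$\sum_b\frac{\beta_b\otimes\beta_b}{|\beta_b|}\le\theta K,\qquad h:=\sum_bs_b\beta_b\le1,\qquad \int h\ge1-\delta .$$

*Proof.* Let $\varepsilon=\delta^2/(2\#\mathcal P)$. Let $\mathcal K$ be the set of $u\in L^1(\mu)$ that are bounded above by a finite sum $\sum t_ig_i$, where $t_i\ge0$, the $g_i\ge0$ are simple, and
$$\sum t_i^2\le\varepsilon,\qquad\sum g_i\otimes g_i\le\theta K .$$
This set is convex: multiply two families $(t_i,g_i)$ by $\sqrt\alpha$ and $\sqrt{1-\alpha}$, and take their union.

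It is also dense. Otherwise, by Hahn–Banach, some nonzero $\phi\in L^\infty$ would be bounded above as a functional on $\mathcal K$. Necessarily $\phi\ge0$. Optimizing over the $t_i$ would then bound $\sum(\int\phi g_i)^2$, contradicting (N).

So some such sum $v=\sum t_ig_i$ has $\int(v\wedge1)\ge1-\delta/2$. Divide all $g_i$ by $v\vee1$. Then split each $g_i$ into its restrictions to the cells, keeping the coefficient $t_i$. The resulting family $(t_b,g_b)$ satisfies
$$\sum g_b\otimes g_b\le\theta K,\qquad \sum t_bg_b=v\wedge1,\qquad\sum t_b^2\le\delta^2/2 .$$
Discard the zero terms and those with $t_b>\delta|g_b|$. This lowers the integral by at most $\sum t_b^2/\delta\le\delta/2$. Take $\beta_b=|g_b|g_b$ and $s_b=t_b/|g_b|$. ∎

For a finite, atomless, compactly supported measure $m$ on $\mathbb R^n$ and a finite set $S$, define the **response**
$$R[m,S](v)=\inf\Big\{\int|\nabla u|^2dm:\ u\in C^\infty(\mathbb R^n),\ u|_S=v\Big\}.$$
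It is a nonnegative quadratic form vanishing on constants, and we identify it with its matrix. A **wire** of conductance $\gamma$ is the measure $\gamma\ell\,\mathcal H^1$ on a smooth embedded arc of length $\ell$.

**Lemma 8.**

*(i) If the supports of $m_1,\dots,m_N$ meet pairwise only in $S$, then $R[\sum m_i,S]=\sum R[m_i,S]$.*

*(ii) A wire of conductance $\gamma$ that meets $S$ exactly in its endpoints $a,b$ has response $\gamma(v_a-v_b)^2$.*

*(iii) Let $S\subset\partial B_r$, $\operatorname{supp}m\subset B_r\cup S$, and let $F$ be smooth. Then the infimum $R[m,S](F|_S)$ may be taken over $u\in F+C_c^\infty(B_r)$.*

*Proof.* Suppose $u=u'$ on $S$, and let $\zeta_\rho$ be a cutoff at scale $\rho$ around $S$. Then $u+\zeta_\rho(u'-u)$ has gradient bounded uniformly in $\rho$, so its energy tends to that of $u$. Competitors may therefore be taken equal to any fixed extension $u'$ of $v$ near $S$.

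Outside a neighbourhood of $S$, the supports in (i) are disjoint compact sets, and the support in (iii) is compact in $B_r$. Gluing with cutoffs proves (i) and (iii).

In (ii), the lower bound is Cauchy–Schwarz. For the upper bound, take an almost linear function of arclength that is constant near the ends, and extend it constantly along normals. ∎

## 4. Theorem 1: (c) implies (b)

We use only $K\ge c$, (S) and (N). The conductivity is built outwards, one shell at a time. The networks we use have kernels that stay strictly below $K$. This gap lets each shell correct the smoothing error of the previous one.

### The induction

Stage $j$ consists of the following data.

- A radius $r_j<1$ and a finite set of nodes $S_j\subset\partial B_{r_j}$.
- A finite absolutely continuous measure $m_j$, with compact support in $B_{r_j}\cup S_j$ and density smooth off $S_j$. We put $R_j=R[m_j,S_j]$.
- Simple functions $\beta_a\ge0$ with $|\beta_a|>0$, for $a\in S_j$.
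- A step kernel $L_j$ with $c/2\le L_j\le(1-\theta_j)K$, where $\theta_j=3^{-j}/2$.

We require
$$K_j:=\sum_{a,a'\in S_j}\big[(R_j+\operatorname{diag}|\beta_a|)^{-1}\big]_{aa'}\,\beta_a\otimes\beta_{a'}\ \le\ L_j .\tag{4}$$
Here $K_j$ is the jump kernel one would get by joining each node $a$ to $\Gamma$ with the distributed conductance $\beta_a\mu$. We also keep a finite list $\mathcal G_j$ of continuous functions on $\overline\Omega$. It depends only on stages up to $j$ and is specified in Step 6.

To start, choose $r_{-1}<r_0<1$ so that $B_{r_{-1}}$ contains the given compact set. Let $m_0=\chi w_0\,dx$, where $0\le\chi\in C_c^\infty(B_{r_0})$ equals $1$ on $B_{r_{-1}}$. Let $S_0=\emptyset$, $K_0=0$ and $L_0=c/2$.

Now fix stage $j$ and put $\theta=\theta_{j+1}$. Let $\delta>0$ be small, and in particular
$$\delta\Big(1+\sum_{a\in S_j}|\beta_a|+\|L_j-K_j\|_\infty\Big)\le2^{-j}.\tag{5}$$
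Error terms in Steps 1–3 refer to $\delta\to0$ with stage $j$ fixed.

### Step 1: new nodes

Take a partition into cells of diameter at most $\delta$ that refines those of $L_j$ and of all the $\beta_a$. Apply Lemma 7, and put
$$\tau_b=s_b|\beta_b|,\qquad D_{j+1}=\sum_b\frac{\beta_b\otimes\beta_b}{|\beta_b|},$$
$$L_{j+1}=\max\big(L_j+D_{j+1}+\theta c,\ (1-\theta)K^{(j+1)}\big).$$
Then $L_{j+1}\le(1-\theta)K$, and the sequence $L_j$ will increase to $K$. For each cell $I$,
$$\sum_{b:\,I_b=I}\tau_b=\int_Ih\le\mu(I).$$

Identify the indices $b$ with distinct points of a sphere $\partial B_{r_{j+1}}$, where $r_j<r_{j+1}<1$. These points form $S_{j+1}$. We choose them so that $|x-b|\le3\delta$ for $x\in I_b$, and
$$\int|x-b|^2\beta_b(x)\le\iint|x-y|^2\frac{\beta_b(x)\beta_b(y)}{|\beta_b|}+\frac{\delta}{\#S_{j+1}} .\tag{6}$$
This is possible because, by averaging, some point of $I_b$ satisfies (6) without the last term. We take $b$ close to that point.

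### Step 2: wires

Add wires with the following conductances:
$$\beta_a(I_b)\,\tau_b\quad\text{between }a\in S_j\text{ and }b\in S_{j+1},$$
$$(L_j-K_j)(I_b,I_{b'})\,\tau_b\tau_{b'}\quad\text{between distinct }b,b'\in S_{j+1}.$$
Here $\beta_a(I_b)$ denotes the constant value on the cell, and similarly for kernels. The conductances are nonnegative by (4).

Apart from their endpoints, we place the wires in the shell $r_j<|x|<r_{j+1}$. Each has length at most three times the distance between its endpoints. Since $n\ge3$, general position makes them disjoint apart from endpoints. This is the only use of the dimension.

Let $\pi_j$ be the sum of the wires, and put $\tilde m=m_j+\pi_j$ and $\tilde R=R[\tilde m,S_{j+1}]$. By Lemma 8,
$$\tilde R(y)=\min_v\Big[R_j(v)+\sum_{a,b}\beta_a(I_b)\tau_b(v_a-y_b)^2\Big]+\tfrac12\sum_{b,b'}(L_j-K_j)(I_b,I_{b'})\tau_b\tau_{b'}(y_b-y_{b'})^2 .$$

Let $K'$ be given by the formula in (4), with $\int\beta_ah$ in place of $|\beta_a|$. The minimum above is a nonnegative quadratic form that vanishes on constants. Its off-diagonal entries are $-K'(I_b,I_{b'})\tau_b\tau_{b'}$. Hence
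$$\tilde R(y)=\tfrac12\sum_{b,b'}C(I_b,I_{b'})\tau_b\tau_{b'}(y_b-y_{b'})^2,\qquad C=L_j+K'-K_j .$$
Since $\int(1-h)\le\delta$, we have $C\to L_j$ uniformly. In particular $0\le C\le M:=\sup L_j+1$ for small $\delta$, and
$$|\tilde R(F)-\mathcal E_{L_j}(F)|\le o(1)\|\nabla F\|_\infty^2\qquad(F\in\mathcal D).\tag{7}$$

### Step 3: the new kernel

Let $\tilde K$ be the kernel (4) formed from $\tilde R$ and the $\beta_b$. Put $B=\operatorname{diag}|\beta_b|$ and $W_{bb'}=C(I_b,I_{b'})\tau_b\tau_{b'}$. Let $V$ be the diagonal matrix of row sums of $W$. Then $\tilde R=V-W$ and $0\le V\le M\delta B$. Therefore
$$(\tilde R+B)^{-1}=\sum_{i\ge0}\big((B+V)^{-1}W\big)^i(B+V)^{-1},$$
and every term has nonnegative entries.

- The term $i=0$ is at most $B^{-1}$.
- The entries of the term $i=1$ equal $C(I_b,I_{b'})s_bs_{b'}$ times a factor in $[(1+M\delta)^{-2},1]$.
- For $i\ge2$ the entries are at most $M^i\delta^{i-1}s_bs_{b'}$, because $\sum_b\tau_bs_b\le\delta$.

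Since $h=\sum s_b\beta_b\le1$, we obtain
$$(1+M\delta)^{-2}\,C\cdot(h\otimes h)\ \le\ \tilde K\ \le\ D_{j+1}+C+O(\delta).$$
Now fix $\delta$ so small that $\tilde K\le L_{j+1}-\theta c/2$, that $\iint(L_j-\tilde K)_+<2^{-j}$, and that the $o(1)$ in (7) is less than $2^{-j}$.

### Step 4: smoothing

Let $\eta\ge0$ be smooth and positive exactly on $\Sigma=\{r_{j-1}<|x|<r_{j+1}\}$. For $|y|\le\varepsilon$ small, $\Theta_y(x)=x+\eta(x)y$ is a diffeomorphism that is the identity off $\Sigma$.

Let $\phi_\varepsilon$ be a mollifier supported in $B_\varepsilon$. Let $0\le\chi_j\in C_c^\infty(B_{r_{j+1}})$ vanish on $B_{r_{j-1}}$ and be positive on $\{r_{j-1}<|x|\le r_j\}$. Define
$$m_{j+1}=\int(\Theta_y)_\#\tilde m\;\phi_\varepsilon(y)\,dy+\varepsilon\chi_j\,dx .$$

This measure is atomless and has compact support in $B_{r_{j+1}}\cup S_{j+1}$. On $\Sigma$, the first term has the smooth density
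$$p\mapsto\int_\Sigma\eta(x)^{-n}\,\phi_\varepsilon\Big(\frac{p-x}{\eta(x)}\Big)\,\tilde m(dx).$$
It is also smooth near $\overline B_{r_{j-1}}$, since $\tilde m$ is smooth in $B_{r_j}$. So $m_{j+1}$ has a density that is smooth off $S_{j+1}$.

As $\varepsilon\to0$, $m_{j+1}\to\tilde m$ weakly, so $\limsup R_{j+1}(v)\le\tilde R(v)$. Conversely, $\Theta_y$ fixes $S_{j+1}$. Hence for $u|_{S_{j+1}}=v$,
$$(1+\varepsilon\|\nabla\eta\|_\infty)^2\int|\nabla u|^2\,d(\Theta_y)_\#\tilde m\ \ge\int|\nabla(u\circ\Theta_y)|^2\,d\tilde m\ \ge\ \tilde R(v).$$
Thus $R_{j+1}\to\tilde R$, and $K_{j+1}\to\tilde K$ uniformly. Fix $\varepsilon$ so small that (4) holds at stage $j+1$, and
$$\iint(L_j-K_{j+1})_+\le2^{-j},\qquad|R_{j+1}(F)-\mathcal E_{L_j}(F)|\le2^{-j}\|\nabla F\|_\infty^2,\tag{8}$$
$$\Big|\int g\,dm_{j+1}-\int g\,d(m_j+\pi_j)\Big|\le2^{-j}\qquad(g\in\mathcal G_j).\tag{9}$$
This completes the induction.

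We have $r_j\uparrow1$, and $m_i=m_{j+1}$ on $\overline B_{r_j}$ for all $i>j$. So the densities stabilize locally to a smooth function $w$ on $\Omega$. It equals $w_0$ on $B_{r_{-1}}$, and the terms $\varepsilon\chi_j$ make it positive everywhere.

### Step 5: the wires have summable mass

We claim that for fixed $s$ and large $j$,
$$\pi_j(\Omega\setminus Z_{8s})\lesssim\iint\varrho_s\,(L_j-L_{j-1})+2^{-j},\tag{10}$$
with an absolute implied constant. A wire of conductance $\gamma$ from $p$ to $p'$ has mass at most $9\gamma|p-p'|^2$. If it leaves $Z_{8s}$, then one of its endpoints lies outside $Z_{2s}$.

For such a wire from $b$ to $b'$, one of $I_b,I_{b'}$ misses $Z_s$. The total mass of these wires is therefore
$$\lesssim\iint(L_j-K_j)(\varrho_s+\delta^2).$$
Now use $L_j-K_j\le(L_j-L_{j-1})+(L_{j-1}-K_j)_+$, together with (5) and (8).

For such a wire from $a$ to $b$, we have $I_b\subset I_a$, and $I_a$ misses $Z_s$. The total mass of these wires is
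$$\lesssim\sum_{a:\,I_a\cap Z_s=\emptyset}\int(|x-a|^2+\delta^2)\beta_a\ \lesssim\iint\varrho_sD_j+2^{-j},$$
by (5) and by (6) at the previous stage. Since $D_j\le L_j-L_{j-1}$, this proves (10).

By (1), the right side of (10) is summable in $j$. Hence, for $F\in\mathcal D$,
$$t_j(F):=\sum_{i\ge j}\Big(\int|\nabla F|^2d\pi_i+2^{-i}\Big)\longrightarrow0 .$$

### Step 6: the limit has the right form

By (8) and monotone convergence, $R_j(F)\to\mathcal E_K(F)$ for every $F\in\mathcal D$.

At stage $j$, for each $k\le j$, use Lemma 8(iii) to choose $U_{jk}\in F_k+C_c^\infty(B_{r_j})$ with
$$\int|\nabla U_{jk}|^2dm_j\le R_j(F_k)+2^{-j}.$$
Choose also a continuous $\zeta_j:\overline\Omega\to[0,1]$ equal to $0$ on $\overline B_{r_j}$ and to $1$ near $\Gamma$. The list $\mathcal G_j$ consists of all earlier lists together with the functions $|\nabla U_{jk}|^2$ and $\zeta_j|\nabla F_k|^2$, for $k\le j$.

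Each of these new functions $g$ is at most $|\nabla F_k|^2$ outside $B_{r_j}$, where all later wires lie. So (9) gives
$$\int g\,dm_i\le\int g\,dm_j+t_j(F_k)\qquad(i\ge j).\tag{11}$$

Take first $g=\zeta_j|\nabla F_k|^2$, for which $\int g\,dm_j=0$. Letting $i\to\infty$ shows that $w|\nabla F_k|^2$ is integrable. For every $s$, some $F_k$ has $|\nabla F_k|\ge\frac12$ off $Z_s$, so $w$ is a conductivity. Moreover, for large $i$,
$$R_i(F_k)\le\int|\nabla F_k|^2dm_i\le\int w|\nabla F_k|^2+t_j(F_k).$$
Let $i\to\infty$ and then $j\to\infty$. By density, $\mathcal E_K(F)\le\int w|\nabla F|^2$ for all $F\in\mathcal D$. That is, $\mathcal E_K\le Q_w$.

Now take $g=|\nabla U_{jk}|^2$ in (11). This gives
$$Q_w(F_k|_\Gamma)\le\int w|\nabla U_{jk}|^2\le R_j(F_k)+2^{-j}+t_j(F_k)\longrightarrow\mathcal E_K(F_k).$$
Hence $Q_w=\mathcal E_K$. Since (b) trivially implies (a), Theorem 1 is proved. ∎

## 5. Proof of Theorem 3

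We may assume that $J\ne0$ and that $J$ does not charge the diagonal. By (1), $J$ is $\sigma$-finite. Let $\Pi$ be an equivalent probability measure.

Let $\mathcal Y$ be the set of measurable families $\xi=(\xi_{xy})$ of paths $[0,1]\to\overline\Omega$ from $x$ to $y$ with Lipschitz constant at most $2|x-y|$. It is complete for the metric $\int\|\xi_{xy}-\xi'_{xy}\|_\infty\,d\Pi$. Define $m_\xi$ by
$$\int g\,dm_\xi=2\iint|x-y|^2\int_0^1g(\xi_{xy}(t))\,dt\;J(dx,dy).$$
For continuous $g$ vanishing near $Z$, this is finite and continuous in $\xi$, by (1). Cauchy–Schwarz along each path gives $Q_{m_\xi}\ge\mathcal E_J$.

The sets
$$O_{k,\varepsilon}=\{\xi:Q_{m_\xi}(F_k|_\Gamma)<\mathcal E_J(F_k)+\varepsilon\},\qquad O_\varepsilon=\{\xi:(\Pi\otimes dt)(\xi_{xy}(t)\in\Gamma)<\varepsilon\}$$
are open, by upper semicontinuity. If they are dense, Baire's theorem gives a $\xi$ with $Q_{m_\xi}=\mathcal E_J$ and $m_\xi(\Gamma)=0$, as required.

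Taking convex combinations with straight chords shows that $O_\varepsilon$ is dense. It also shows that, for $O_{k,\varepsilon}$, we need only approximate families $\xi$ with Lipschitz constants at most $(2-\alpha)|x-y|$, for some $\alpha>0$.

Choose $s$ so that $F_k$ is constant on $Z_{10s}$, and let $\delta$ be small. By separability of the space of paths, we can split the pairs $(x,y)$ into a set $Y_0$ with $(\Pi+\varrho_sJ)(Y_0)<\delta$ and finitely many sets $Y_e\ni(x_e,y_e)$ on which
$$\|\xi_{xy}-\xi_{x_ey_e}\|_\infty\le\delta|x_e-y_e| .$$

Approximate each $\xi_{x_ey_e}$, within $\delta|x_e-y_e|$, by a smooth embedded arc $\xi_e$ of constant speed $\ell_e=(2-\sqrt\delta)|x_e-y_e|$ that meets $\Gamma$ exactly in its endpoints $x_e',y_e'$. The speed is raised to $\ell_e$ by adding small oscillations. As $n\ge3$, these arcs can be taken disjoint.

Define a new family $\xi'$ as follows.

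- For $(x,y)\in Y_e$, go from $x$ to $x_e'$ along $\Gamma$ in time $2\delta$, traverse $\xi_e$ in time $1-4\delta$, and go from $y_e'$ to $y$ along $\Gamma$.
- For $(x,y)\in Y_0$, follow a shortest geodesic of $\Gamma$.

For small $\delta$, the family $\xi'$ lies in $\mathcal Y$ and is within $O(\delta)$ of $\xi$.

By Lemma 8, there is a smooth $U$, equal to $F_k$ near $\Gamma$, for which each $\int_0^1|\nabla U(\xi_e(t))|^2dt$ is arbitrarily close to $(F_k(x_e')-F_k(y_e'))^2/\ell_e^2$. The arcs then contribute at most $\mathcal E_J(F_k)+O(\sqrt\delta)$ to $\int|\nabla U|^2dm_{\xi'}$. The portions on $\Gamma$ contribute $O(\delta)$. Both estimates use (1). So $\xi'\in O_{k,\varepsilon}$ for small $\delta$. ∎

## 6. Proof of Theorem 4

Divergence-free conductivities and their convex potentials appear in [DDO]. For uniformly convex limit potentials, convergence of harmonic functions on Tutte embeddings is proved in [BCLR]. We need a continuity statement with no ellipticity at all, which is Lemma 10 below.

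We use four published results.

- **(Radó's estimate** [GT, Lemma 12.6]**.)** If $A>0$ and $A:D^2u=0$ in the disc, with $u|_\Gamma=f$ smooth, then $|\nabla u|\le C(f)$, independently of $A$.
- **(Ingerman–Morrow** [IM]**.)** For a conductivity that is smooth and positive on the closed disc, the jump kernel of its DtN form is circularly totally nonnegative. The matrix case reduces to the scalar case by isothermal coordinates.
- **(Planar networks** [CIM, CGV]**.)** Let $M$ be a symmetric matrix with zero row sums, indexed by points of $\Gamma$. Suppose $\det[-M_{p_iq_l}]\ge0$ for all distinct $p_1,\dots,p_N,q_N,\dots,q_1$ in cyclic order. Then $M$ is the response matrix of a finite resistor network embedded in the disc.
- **(Tutte's theorem** [Fl]**.)** Give the edges of a triangulated disc positive conductances, and place its boundary vertices in order on $\Gamma$. Placing the other vertices harmonically gives a straight-line embedding.

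Call a string *smooth* if it has a smooth, positive definite density on $\overline\Omega$. Weak limits of strings are strings. If $\tau$ denotes the unit tangent of $\Gamma$, then $\tau\otimes\tau\,\kappa$ is a string for every finite positive measure $\kappa$ on $\Gamma$.

**Lemma 9.** *Every planar string is a weak limit of smooth strings.*

*Proof.* Mollify $\sigma|_\Omega$ at scale $\varepsilon$, restrict to $\overline B_{1-2\varepsilon}$, dilate to $\overline\Omega$, and add $\varepsilon I$. This gives smooth strings converging to $\sigma|_\Omega$. Hence $\sigma|_\Omega$ and $\sigma|_\Gamma$ are both strings.

Testing $\sigma|_\Gamma$ with $\Phi=(1-|x|^2)x$ shows that $\sigma|_\Gamma=\tau\otimes\tau\,\kappa$. Approximate $\kappa$ by finitely many atoms. Replace each atom by a uniform measure on a short open chord, multiplied by the projection onto the chord's direction. The results are strings that do not charge $\Gamma$, so the first part applies to them. ∎

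**Lemma 10.** *If strings $\sigma_i$ converge weakly to $\sigma$, then $Q_{\sigma_i}(f)\to Q_\sigma(f)$ for all smooth $f$.*

*Proof.* By Lemma 9 and a diagonal argument, it suffices to treat smooth $\sigma_i$. Clearly $\limsup Q_{\sigma_i}(f)\le Q_\sigma(f)$.

Write $\langle\Phi,\Psi\rangle_\sigma=\int\Phi\cdot d\sigma\,\Psi$. Let $F$ extend $f$, and let $F+v_i$ be the minimizer for $\sigma_i$. Since $\operatorname{div}\sigma_i=0$, it solves $\sigma_i:D^2(F+v_i)=0$. By Radó's estimate the $v_i$ are uniformly Lipschitz. Along a subsequence of any given subsequence, they converge uniformly to a Lipschitz function $v$ vanishing on $\Gamma$.

For smooth $\Phi$, integration by parts gives
$$\langle\Phi,\nabla v_i\rangle_{\sigma_i}=-\int v_i\,\nabla\Phi:d\sigma_i\ \longrightarrow\ -\int v\,\nabla\Phi:d\sigma=:\Lambda(\Phi).$$
Put $e=-\Lambda(\nabla F)$. The Euler equation gives $\|\nabla v_i\|_{\sigma_i}^2=-\langle\nabla F,\nabla v_i\rangle_{\sigma_i}\to e$. Hence
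$$Q_{\sigma_i}(f)\to\|\nabla F\|_\sigma^2-e,\qquad\Lambda(\Phi)^2\le e\,\|\Phi\|_\sigma^2 .$$

Choose uniformly Lipschitz $\phi_l\in C_c^\infty(\Omega)$ converging uniformly to $v$. After passing to convex combinations, $\nabla\phi_l$ converges in $L^2(\sigma)$ to some $G$. Since $\sigma$ is a string, $\langle\Phi,G\rangle_\sigma=\Lambda(\Phi)$. Therefore $\|G\|_\sigma^2\le e$ and $\langle\nabla F,G\rangle_\sigma=-e$. It follows that
$$Q_\sigma(f)\le\|\nabla F+G\|_\sigma^2\le\|\nabla F\|_\sigma^2-e=\lim Q_{\sigma_i}(f).\qquad∎$$

**(a) implies (b).** This follows from Lemmas 9 and 10.

**(b) implies (c).** Section 2 is valid for $n=2$, so $Q_{A_i}=\mathcal E_{J_i}$. Testing with the coordinate functions shows that the measures $|x-y|^2J_i$ have bounded mass. Let $\rho$ be a weak limit point.

The function $(f(x)-f(y))^2/|x-y|^2$ extends continuously to the diagonal, with value $|f'|^2$. So $Q$ has the form in (c), with $\kappa=\frac12\rho|_{\rm diag}$ and $J=|x-y|^{-2}\rho$ off the diagonal.

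By multilinearity and approximation, the determinant condition is unchanged if indicators of arcs are replaced by nonnegative continuous functions supported in the arcs. In this form it passes from $J_i$ to $J$.

**(c) implies (a).** Adding $\tau\otimes\tau\,\kappa$ to a string adds $\int|f'|^2d\kappa$ to its form. So assume $\kappa=0$, and let $\rho=|x-y|^2J$. This is a finite measure that does not charge the diagonal.

Take $N$ equally spaced points $p_i\in\Gamma$, and closed arcs $I_i$ centred at $p_i$ of length $2\pi(1-\varepsilon)/N$. Averaging over rotations, we can arrange that the pairs with a point outside $\bigcup I_i$ have $\rho$-measure at most $2\varepsilon\rho(\Gamma\times\Gamma)$. Put
$$M(f)=\tfrac12\sum_{i\ne l}J(I_i\times I_l)(f(p_i)-f(p_l))^2 .$$
For $x\in I_i$ and $y\in I_l$ with $i\ne l$, we have $|x-y|\gtrsim\varepsilon/N$. Hence
$$\big|(f(p_i)-f(p_l))^2-(f(x)-f(y))^2\big|\le C_\varepsilon\|f'\|_\infty^2\,|x-y|^2\min\Big(1,\frac1{N|x-y|}\Big).$$
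The pairs lying in a common arc have $\rho$-measure tending to $0$. Letting $N\to\infty$ and then $\varepsilon\to0$, dominated convergence gives a sequence of forms $M$ converging to $\mathcal E_J$ on all smooth $f$.

Each $M$ is the response of a planar network, by the hypothesis on $J$. Subdivide its edges and complete it to a triangulation with the same boundary vertices. Giving the added edges small conductances changes the response arbitrarily little.

Take the Tutte embedding of this triangulation, and set
$$\sigma=\sum_e\gamma_e\ell_e\;\tau_e\otimes\tau_e\;\mathcal H^1|_e ,$$
where $\gamma_e,\ell_e,\tau_e$ are the conductance, length and direction of the edge $e$. Harmonicity of the embedding says that $\sigma$ is a string. By Cauchy–Schwarz on each edge and Lemma 8, $Q_\sigma$ is the response of the network.

Linear functions are minimizers for every string, so $\operatorname{tr}\sigma(\overline\Omega)=Q_\sigma(x_1)+Q_\sigma(x_2)$. These masses are therefore bounded, and a subsequence of the strings converges weakly. By Lemma 10, the limit has DtN form $\mathcal E_J$. ∎

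## 7. Proofs of the corollaries

**Corollary 2.** (i) Suppose $\mathcal L_k$ is a DtN map, and take $K,\mu$ from Theorem 1. Testing with functions of disjoint supports shows that $K\,\mu\otimes\mu=k\,dx\,dy$ off the diagonal.

As $k>0$, every $\mu$-null set is Lebesgue-null, so $\mu$ has full support. As $K\ge c$, every Lebesgue-null set is then $\mu$-null. Thus $\mu=\varphi\,dx$ with $\varphi>0$, and $k=K\cdot(\varphi\otimes\varphi)$. This gives the three conditions.

Conversely, decrease $\varphi$ so that it is integrable, and apply Theorem 1 with $\mu$ proportional to $\varphi\,dx$.

(ii) Section 4 used only the lower bound, (S) and (N), so it suffices to check these.

The kernel $k$ is bounded below by a positive constant on bounded sets. Hence $k\ge\varphi\otimes\varphi$ for a positive integrable $\varphi$ that is constant on each annulus $i\le|x|<i+1$. Take $\mu$ proportional to $\varphi\,dx$. Lower semicontinuity gives (S), using products of dyadic cubes.

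For (N) we may assume that $X$ lies in a unit dyadic cube. Put $\kappa_i=\kappa(\sqrt d\,2^{-i})$ for $i\ge0$, and $\kappa_{-1}=0$. Summing over the dyadic subcubes $I$ of side $2^{-i}$, we have
$$\sum_{i=0}^N(\kappa_i-\kappa_{i-1})\sum_I\mathbf 1_I\otimes\mathbf 1_I\le k .$$
By Cauchy–Schwarz, the integral of the left side over $X\times X$ is at least $|X|^2\sum_{i\le N}(\kappa_i-\kappa_{i-1})2^{-id}$. This is unbounded, because $\sum\kappa_i2^{-id}=\infty$.

(iii) Take a minimizing sequence for $Q_w(f)$. By truncation it may be assumed uniformly bounded. Its gradients converge in $L^2(w)$, and a subsequence converges locally to a bounded smooth solution $u$. This solution satisfies
$$\int w\nabla u\cdot\nabla\Phi=\langle\mathcal L_kf,\Phi(\cdot,0)\rangle\qquad\text{for all }\Phi\in C_c^\infty(\mathbb R^{d+1}).$$
Take $\Phi$ independent of $z$ near $z=0$, and integrate by parts over $\{z>\varepsilon\}$. Letting $\varepsilon\to0$ gives the stated limit. ∎

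**Corollary 5.** (i) We have $\psi_0(P)=\mathcal L_k$ with $k(x,y)=\int p_t(x,y)\,\nu(dt)$, where $p_t$ is the heat kernel of $P$. Aronson's upper Gaussian bound [Ar] gives the integrability required of $k$, so Theorem 3 applies.

The kernel $k$ is positive, and it is lower semicontinuous by Fatou's lemma. Aronson's lower bound gives $k\ge\kappa(|x-y|)$ with
$$\kappa(r)=C^{-1}\int t^{-d/2}e^{-Cr^2/t}\,\nu(dt),\qquad\int_{|h|<1}\kappa(|h|)\,dh\gtrsim\nu((0,1]).$$
If $\nu$ is infinite, Corollary 2(ii) applies. If $\nu$ is finite, then $\iint_{X\times X}k\le|X|\,\nu((0,\infty))$, and Corollary 2(i) rules out a conductivity.

(ii) Transfer the conductivity $A$ to the disc. Extend $f$ to a function $F$ that is constant along radii near $\Gamma$. The minimal energy in $B_r$ with boundary values $F$ tends to $Q_A(f)$ as $r\uparrow1$. This is because $F$ has finite energy and $Q_A(f)$ is the infimum over $F+C_c^\infty(\Omega)$.

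On $B_r$ the coefficient is uniformly elliptic, so this minimal energy is the limit of those of its mollifications. The Ingerman–Morrow inequalities therefore pass to $Q_A$, and to pointwise limits of such forms.

The kernel of $\psi_0(-\Delta)$ is $k(|x-y|)$, where $k$ is continuous on $(0,\infty)$ and vanishes at infinity. Concentrating test functions at the points $\pm s_i$ gives $\det[k(s_i+s_l)]\ge0$ for all finite sets of positive $s_i$. So these matrices are positive semidefinite.

By the Bernstein–Widder theorem [Wi, Ch. VI], such a function is the Laplace transform of a positive measure on $\mathbb R$. Since $k$ vanishes at infinity, $k(h)=\int_{(0,\infty)}e^{-sh}\,\alpha(ds)$ with $\alpha\ge0$. Then
$$\psi_0(\xi^2)=\int_{\mathbb R}(1-\cos\xi h)\,k(|h|)\,dh=\int\frac{\xi^2}{\xi^2+s^2}\,\frac{2\,\alpha(ds)}s .$$
This is the Stieltjes representation of a complete Bernstein function. ∎
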